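\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\stcon}{\textup{\textsc{stcon}}}
\newcommand{\pstcon}{\textup{\textsc{planar-stcon}}}
\newcommand{\fstcon}{\textup{$p$-\textsc{framed-stcon}}}
\newcommand{\SPACE}{\textup{SPACE}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\lf}{\operatorname{left}}
\newcommand{\rf}{\operatorname{right}}
\newcommand{\tO}{\widetilde O}

\title{Directed planar reachability in almost logarithmic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The directed planar reachability problem asks whether one given vertex of a
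planar digraph can be reached from another. We show that it is decidable in
deterministic space $\log n\cdot 2^{O(\sqrt{\log\log n})}$. The best previous
bound was Savitch's $O(\log^2n)$, even for acyclic planar digraphs. It follows
that the problem is not NL-complete unless all of NL is decidable in space
$\log^{1+o(1)}n$. The proof goes through parameterized logarithmic space. We
define a parameter of plane digraphs that is invariant under duality, and give a
logarithmic space reduction to planar instances of size polynomial in this
parameter. A self-reduction then makes the parameter small, by alternately
pruning the digraph and passing to its dual.
\end{abstract}

\section{Introduction}

The reachability problem \stcon{} asks, for a digraph and two of its vertices
$s$ and $t$, whether there is a path from $s$ to $t$. It is complete for NL, and
Savitch~\cite{Sav70} showed how to solve it in deterministic space
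$O(\log^2n)$. For undirected graphs logarithmic space suffices, by Reingold's
theorem~\cite{Rei08}. A central intermediate case is the following.

\begin{center}
\begin{tabular}{|r p{11cm}|}
\hline
\multicolumn{2}{|l|}{\pstcon}\\
\textit{Instance:}& A planar digraph $G$ and two vertices $s,t$.\\
\textit{Problem:}& Is $t$ reachable from $s$ in $G$?\\
\hline
\end{tabular}
\end{center}

This problem is hard for L, and it is equivalent under logarithmic space
reductions to its own complement and to reachability in directed grid
graphs~\cite{ADR05,ABCDR09}. It lies in unambiguous logarithmic
space~\cite{BTV09}. Reachability on any fixed surface reduces to
it~\cite{KV10}, and so does reachability in digraphs that exclude $K_{3,3}$ or
$K_5$ as a minor~\cite{TW09}. None of this has lowered the deterministic space
bound. As far as we know, it has been open whether space $o(\log^2n)$ suffices,
even for grid graphs in which every edge points east or south. We refer
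to~\cite{Vin14} for a survey.

Better bounds are known for \emph{acyclic} planar digraphs with \emph{few
sources}. Logarithmic space suffices for one source~\cite{ABCDR09} and for
$O(\log n)$ sources~\cite{SBV10}. The strongest result of this kind, and the one
closest to ours, is due to Stolee and Vinodchandran~\cite{SV12}. They reduce an
acyclic planar instance with $m$ sources, in logarithmic space, to an instance
of \stcon{} with $O(m)$ vertices. This gives space $O(\log n+\log^2m)$, which
improves on Savitch's bound when $m\le n^{o(1)}$.

Such a bound places a problem in \emph{parameterized logarithmic space}, that
is, space $f(k)+O(\log n)$ for parameter $k$. Chen, Elberfeld and
M\"uller~\cite[Section~5]{CEM19}, sharpening a classical argument
(see~\cite{Wig92}), showed that an algorithm of this type can have consequences
for instances whose parameter is large. If paths of length at most $k$ can be
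detected in space $f(k)+O(\log n)$, then $\stcon\in\SPACE(o(\log^2n))$. Their
proof runs the assumed algorithm along a chain of about $\log n/\log k$
digraphs, each the $k$-th power of its predecessor and none of them stored. The
space used is
\begin{equation}\label{eq:cem}
O\Big(\frac{\log n}{\log k}\cdot\big(f(k)+\log n\big)\Big).
\end{equation}
They use this implication to derive lower bounds for model-checking from the
hypothesis that \emph{Savitch's Theorem is optimal}, meaning
$\textup{NL}\not\subseteq\SPACE(o(\log^2n))$.

\paragraph{Our contributions.}
We use the idea behind~\eqref{eq:cem} to obtain an unconditional algorithm.

\begin{thm}\label{thm:main}
\pstcon{} is decidable in deterministic space
\[
\log n\cdot 2^{O(\sqrt{\log\log n})}.
\]
In particular, it belongs to $\SPACE(\log^{1+\varepsilon}n)$ for every
$\varepsilon>0$.
\end{thm}

This also bears on the question whether the problem is complete for NL.

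\begin{cor}\label{cor:nl}
If \pstcon{} is \textup{NL}-hard under logarithmic space reductions, then
$\textup{NL}\subseteq\SPACE(\log^{1+o(1)}n)$. In particular, it is not
\textup{NL}-complete if Savitch's Theorem is optimal.
\end{cor}

Powers of a planar digraph need not be planar, so we need a different parameter
and a different chain. Our parameter is the size of a \emph{frame}
(Definition~\ref{df:frame}). A frame lists vertices from which every vertex is
reachable, and vertices of which every vertex reaches at least one. It does the
same for the dual digraph. Let \fstcon{} be the reachability problem for plane
digraphs given with a frame. The first ingredient of Theorem~\ref{thm:main} is a
kernel for this problem.

\begin{thm}\label{thm:kernel}
There is a logarithmic space algorithm that maps an instance of \fstcon{} with
parameter $k$ to an equivalent instance of \pstcon{} with $O(k^4)$ vertices and
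edges.
\end{thm}

On acyclic digraphs the reduction of~\cite{SV12} has a smaller parameter and a
smaller output. Theorem~\ref{thm:kernel} has two other features that we need:
the input may have cycles, and the output is planar again.

The second ingredient is the chain. We write $\tO(x)$ for $x(\log x)^{O(1)}$.

\begin{thm}\label{thm:self}
There is an algorithm that, given an instance of \pstcon{} of length $n$ and an
integer $d$ with $\log^2n\le d\le n$, decides the instance by calling a
subroutine for \fstcon{} on instances of length $n^{O(1)}$ and parameter
$O(d^{12})$. If each call needs space at most $\sigma$, then the algorithm runs
in space
\[
O\Big(\frac{\log n}{\log d}\cdot\big(\sigma+\tO(\log n)\big)\Big).
\]
\end{thm}

Solving the kernels with Savitch's algorithm and choosing
$\log d\approx\sqrt{\log n}$ already gives space $\tO(\log^{3/2}n)$. Since the
kernels are planar, we can instead solve them recursively, and this gives
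Theorem~\ref{thm:main}.

\section{Preliminaries}

Logarithms are binary, except for $\ln$. All algorithms are deterministic.

\subsection{Plane digraphs}

Graphs and digraphs may have loops and parallel edges. In a digraph, paths,
walks and cycles are directed, while connectivity and components refer to the
underlying undirected graph. Every vertex reaches itself. An edge is
\emph{cyclic} if it lies on a cycle. A \emph{source} has no incoming edge and a
\emph{sink} has no outgoing edge. An \emph{out-forest} is an acyclic digraph
with in-degrees at most one. Its components are its \emph{trees}, and their
sources are its \emph{roots}. The digraph $G^\rev$ is $G$ with all edges
reversed.

A \emph{plane digraph} is a connected digraph with at least one edge, embedded
in the oriented sphere. It is encoded by the cyclic order of the half-edges at
each vertex. A \emph{corner} is the angle between a half-edge and the next one
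in this order. There are $2|E(G)|$ corners, and each belongs to one vertex and
one face.

Each edge $e$ has a face $\lf(e)$ on its left and a face $\rf(e)$ on its right,
possibly the same. The \emph{dual} $G^*$ is the plane digraph whose vertices are
the faces of $G$ and which has an edge $e^*$ from $\lf(e)$ to $\rf(e)$ for each
edge $e$ of $G$. We use two standard facts:
\begin{equation}\label{eq:dual}
G^{**}=G^\rev,\qquad
e\text{ is cyclic in }G\iff e^*\text{ is not cyclic in }G^*.
\end{equation}
The second holds because every edge lies either on a cycle or in a minimal
directed cut, but not both, and the minimal directed cuts of $G$ correspond to
the cycles of $G^*$.

We need the separator theorem only as an existence statement.

\begin{thm}[Lipton and Tarjan~\cite{LT80}]\label{thm:lt}
For every $r\ge1$, every planar graph with $N$ vertices has a set of
$O(N/\sqrt r)$ vertices whose removal leaves components with at most $r$
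vertices each.
\end{thm}

\subsection{Space complexity}\label{sec:space}

We compose algorithms in the usual way. An intermediate result is never stored.
When one of its bits is needed, the current computation is suspended and the bit
is recomputed. Hence a chain of $r$ computations, each running in space $\sigma$
with input and output of length at most $2^{O(\sigma)}$, runs in space
$O(r\sigma)$.

Components and spanning trees of undirected graphs are computable in logarithmic
space~\cite{Rei08}, and so are planar embeddings~\cite{AM04,Rei08}. The same
holds for faces and duals, and for following a walk in which each edge is
determined in logarithmic space by the previous one. We use these routines
without further comment. We also rely on two further results.

\begin{thm}[Allender, Datta and Roy~\cite{ADR05}; see also~\cite{ABCDR09}]
\label{thm:adr}
\pstcon{} reduces in logarithmic space to its restriction to instances that have
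a planar embedding with $s$ and $t$ on a common face.
\end{thm}

\begin{thm}[Ahmadinejad et al.~{\cite[Theorem~1.1]{AKM20}}]\label{thm:walks}
Given an undirected multigraph with encoding length $N$, vertices $u,v$ and
positive integers $T,L$, one can compute in space $\tO(\log(NTL))$, up to
additive error $1/L$, the probability that a random walk of $T$ steps from $u$
ends in $v$.
\end{thm}

The cited statement has error $1/N^{O(1)}$. The form above follows by padding
the graph.

\section{Frames and planar kernels}

In this section we introduce the parameter and prove Theorem~\ref{thm:kernel}.

\subsection{Definitions}

A \emph{root set} of a digraph is a set $Z$ of vertices such that every vertex
is reachable from some member of $Z$.

\begin{defi}\label{df:frame}
A \emph{frame} of a plane digraph $G$ is a tuple $Z=(Z_0,Z_1,Z_2,Z_3)$ of root
sets of $G$, $G^*$, $G^\rev$ and $(G^*)^\rev$, in this order. Its \emph{size} is
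$|Z|:=|Z_0|+|Z_1|+|Z_2|+|Z_3|$.
\end{defi}

Thus $Z_0$ and $Z_2$ consist of vertices of $G$, while $Z_1$ and $Z_3$ consist
of faces.

\begin{center}
\begin{tabular}{|r p{11cm}|}
\hline
\multicolumn{2}{|l|}{\fstcon}\\
\textit{Instance:}& A plane digraph $G$, a frame $Z$ of $G$, and two vertices $s,t$.\\
\textit{Parameter:}& $k=|Z|$.\\
\textit{Problem:}& Is $t$ reachable from $s$ in $G$?\\
\hline
\end{tabular}
\end{center}

That $Z$ is a frame is a promise. It will hold by construction whenever we use
this problem.

\begin{exa}
Every plane digraph has the \emph{trivial frame}, in which all four sets are as
large as possible. If $G$ is acyclic, then $G^*$ is strongly connected
by~\eqref{eq:dual}. In this case the sources, the sinks and a single face give a
frame.
\end{exa}

\subsection{Observations}

\begin{lem}\label{lem:frames}
Let $Z$ be a frame of $G$.
\begin{enumerate}
\item $(Z_1,Z_2,Z_3,Z_0)$ is a frame of $G^*$.
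\item Let $H$ be a connected subgraph of $G$ with at least one edge. Map each
face of $G$ to the face of $H$ that contains it. Then the images of $Z_1$ and
$Z_3$ are root sets of $H^*$ and $(H^*)^\rev$, respectively.
\end{enumerate}
\end{lem}

\begin{proof}
Statement (1) follows from $G^{**}=G^\rev$. The map in (2) is surjective, and it
sends an edge of $G^*$ either to an edge of $H^*$ or to a single vertex. So it
sends walks to walks.
\end{proof}

We call the images in (2) the \emph{projections} of $Z_1$ and $Z_3$ to $H$.

A corner is a \emph{switch} if its half-edges are both incoming or both
outgoing. For a face $f$, let $a(f)$ be the number of its switches. For a vertex
$v$, let $a(v)$ be the number of its corners that are \emph{not} switches. These
numbers count changes of direction around $f$ and around $v$, so they are even.
The next lemma is an instance of the combinatorial index formula~\cite{Gla73}.

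\begin{lem}\label{lem:index}
Let $Z$ be a frame of $G$ of size $k$. Every vertex with $a(v)=0$ is in
$Z_0\cup Z_2$, and every face with $a(f)=0$ is in $Z_1\cup Z_3$. Moreover, with
$x$ ranging over vertices and faces,
\[
\sum_{a(x)\ge4}a(x)\le4k.
\]
\end{lem}

\begin{proof}
A vertex with $a(v)=0$ is a source or a sink of $G$, and a face with $a(f)=0$ is
a source or a sink of $G^*$. This gives the first claim. Every corner is counted
by exactly one $a(x)$, so Euler's formula gives $\sum_x(a(x)-2)=-4$. At most $k$
terms are negative, and they equal $-2$. Hence
$\sum_{a(x)\ge4}(a(x)-2)\le2k$. Finally, $a\le2(a-2)$ for $a\ge4$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:kernel}}

We push a walk from $s$ to $t$ to the left, face by face, as in the theory of
planar flows~\cite{KNK93}. When it cannot be pushed further, it follows $O(k)$
canonical walks that start or end at special vertices. These walks may intersect
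very often. We therefore shortcut them, so that only polynomially many
intersections in $k$ remain.

\paragraph{Special vertices.}
Let $(G,Z,s,t)$ be an instance with $|Z|=k$. We first arrange that
\begin{equation}\label{eq:deg}
\deg(v)\le\max\{3,a(v)\}\quad\text{for every vertex }v.
\end{equation}
The half-edges at $v$ form $\max\{1,a(v)\}$ maximal cyclic intervals of the same
direction. We detach each outgoing interval with at least two half-edges from
$v$, and connect $v$ to it by one new edge followed by a binary tree directed
away from $v$, keeping the order. Incoming intervals are treated symmetrically.
All new vertices have degree three.

Reachability between old vertices is unchanged, and each new vertex lies on a
walk between old vertices. The faces stay the same, and the dual only gains
edges. So $Z$ is still a frame, and we may assume~\eqref{eq:deg}.

A vertex $v$ is \emph{special} if one of the following holds:
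\begin{itemize}
\item[--] $v\in\{s,t\}$;
\item[--] $a(v)\ne2$;
\item[--] some corner of $v$ is a switch of a face $f$ with $a(f)\ge4$ or
$f\in Z_3$.
\end{itemize}
By Lemma~\ref{lem:index} and~\eqref{eq:deg}, there are $O(k)$ special vertices
and their degrees sum to $O(k)$.

The other vertices are \emph{ordinary}. At an ordinary vertex the incoming
half-edges form one nonempty interval and the outgoing ones form another. We
picture the former arriving from below and the latter leaving upwards. So there
is a \emph{leftmost} incoming edge and a \emph{leftmost} outgoing edge.

Consider a walk with vertices $v_0,\ldots,v_l$. A \emph{bend} is a pair $i<j$
such that $v_i,\ldots,v_j$ are all ordinary, the walk does not leave $v_i$ by
the leftmost outgoing edge, and it does not enter $v_j$ by the leftmost incoming
edge.

\begin{lem}\label{lem:taut}
If $t$ is reachable from $s$, then some walk from $s$ to $t$ has no bend.
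\end{lem}

\begin{proof}
Take a walk from $s$ to $t$, and suppose it has a bend $i<j$. Choose the bend
with $j-i$ minimal. Then for $i<h<j$ the walk enters and leaves $v_h$ by the
leftmost edges. So the subwalk from $v_i$ to $v_j$ runs along the boundary of a
single face $f$ on its left, from one switch of $f$ to the next.

Since $v_i$ is ordinary, $a(f)=2$ and $f\notin Z_3$. Hence the subwalk consists
of the edges with $\lf(e)=f$, each taken once, and the edges with $\rf(e)=f$
form another walk from $v_i$ to $v_j$. We replace the former by the latter, and
say that we \emph{push across}~$f$.

We claim that pushing cannot go on forever. Suppose the initial walk uses the
edge $e$ exactly $x(e)$ times. After $\varphi(f)$ pushes across each face $f$,
the number of times $e$ is used is
\[
x(e)-\varphi(\lf(e))+\varphi(\rf(e))\ \ge\ 0.
\]
In an infinite sequence of pushes, the set $I$ of faces pushed across infinitely
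often is nonempty. By the displayed inequality, $\lf(e)\in I$ implies
$\rf(e)\in I$. Every face reaches $Z_3$ in $G^*$, so $I$ meets $Z_3$. But we
never push across a face in $Z_3$.
\end{proof}

\paragraph{Rays and segments.}
The \emph{forward ray} of an edge with a special tail starts with this edge and
leaves each ordinary vertex by the leftmost outgoing edge. It stops on reaching
a special vertex or a vertex it has already visited. Symmetrically, the
\emph{backward ray} of an edge with a special head ends with this edge and is
traced backwards along leftmost incoming edges. There are $O(k)$ rays. Let $A$
be the union of the forward rays and $B$ the union of the backward rays.

In $A$, every ordinary vertex has out-degree one and in-degree at least one.
Comparing the sums of the in-degrees and out-degrees, we see that only $O(k)$
ordinary vertices have in-degree at least two in $A$. Likewise, only $O(k)$ have
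out-degree at least two in $B$. Let $P$ consist of these vertices, the special
vertices, and one common vertex for each pair of a forward ray and a backward
ray that intersect. Then $|P|=O(k^2)$.

Cutting $A$ at the vertices of $P$ splits it into $O(k^2)$ walks, called
\emph{$A$-segments}. The two ends of a segment lie in $P$ and may coincide.
Every vertex of $A$ outside $P$ occurs exactly once as an interior vertex of an
$A$-segment. The $O(k^2)$ \emph{$B$-segments} are defined in the same way.

\begin{lem}\label{lem:segments}
If $t$ is reachable from $s$, then some walk from $s$ to $t$ is a concatenation
of $A$-segments and $B$-segments.
\end{lem}

\begin{proof}
Cut a walk given by Lemma~\ref{lem:taut} at all its visits to special vertices.
Let $v_0,\ldots,v_l$ be one of the parts. Let $i\ge1$ be least such that $i=l$
or the walk does not leave $v_i$ by the leftmost outgoing edge. Then $v_i$ lies
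on the forward ray of the first edge. As there is no bend, the walk enters each
$v_j$ with $i<j<l$ by the leftmost incoming edge. So $v_i$ also lies on the
backward ray of the last edge.

These two rays therefore have a common vertex $z\in P$. Now $v_0$ reaches $z$ in
$A$, and $z$ reaches $v_l$ in $B$. A walk in $A$ or in $B$ between vertices of
$P$ is a concatenation of segments.
\end{proof}

\paragraph{The kernel.}
We split each $B$-segment $\beta=(b_0,\ldots,b_l)$ into \emph{links} and
\emph{jumps}. Starting with $j=0$, repeat the following two steps.
\begin{enumerate}
\item Let $i>j$ be least such that $i=l$ or $b_i$ lies in $A$. The subwalk
$(b_j,\ldots,b_i)$ is a link. If $i=l$, stop.
\item Otherwise $b_i$ is interior to a unique $A$-segment $\alpha$. Reset $j$ to
the largest index such that $b_j$ is interior to $\alpha$. The pair $(b_i,b_j)$
is a jump on $\alpha$.
\end{enumerate}
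Each $\beta$ has at most one jump on each $\alpha$. So there are $O(k^4)$ links
and jumps. Let $P'$ consist of $P$ and the ends of all jumps. Cut the
$A$-segments at $P'$, and call the parts \emph{short segments}. The kernel $G'$
has vertex set $P'$ and the following edges:
\begin{itemize}
\item[(a)] for each short segment and each link, an edge from its first vertex
to its last;
\item[(b)] for each jump $(x,y)$ on an $A$-segment $\alpha$ such that $y$
precedes $x$ on $\alpha$, the reverses of the edges in (a) that come from the
short segments of $\alpha$ between $y$ and $x$.
\end{itemize}
We drop loops and repeated edges.

The interiors of the short segments lie in $A$, and the interiors of the links
lie outside $A$. So all these interiors are pairwise disjoint, and they avoid
$P'$. Thus the edges in (a) can be drawn along $G$ without crossings. The edges
in (b) run parallel to them. Hence $G'$ is planar, and it has $O(k^4)$ vertices
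and edges.

If $(u,v)$ is an edge of $G'$, then $u$ reaches $v$ in $G$. This is clear for
(a). In (b), the vertex $x$ reaches $y$ along a $B$-segment, and $y$ reaches $x$
along $\alpha$. So all vertices of $\alpha$ between $y$ and $x$ reach each
other.

Conversely, $x$ reaches $y$ in $G'$ for every jump $(x,y)$, by edges of type (a)
or of type (b). So the first vertex of every $A$-segment and every $B$-segment
reaches its last vertex in $G'$. By Lemma~\ref{lem:segments}, if $s$ reaches $t$
in $G$, then it does so in $G'$.

The construction consists of a fixed number of stages. Each of them inspects
corners, counts degrees, or follows a constant number of rays or segments at a
time. So it runs in logarithmic space. This proves
Theorem~\ref{thm:kernel}.\qed

\section{Dividing planar graphs in small space}

The self-reduction needs an algorithmic version of Theorem~\ref{thm:lt}. We can
afford a polynomial loss in the size of the components.

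\begin{prop}\label{prop:divide}
Given a planar graph $H$ with $N$ vertices and maximum degree at most three, and
an integer $d\ge\max\{2,\log N\}$, one can compute in space $\tO(\log(Nd))$ a
set $Y$ of at most $N/d$ edges such that every component of $H-Y$ has
$O(d^{12})$ vertices.
\end{prop}

As in the partition oracle of Kumar, Seshadhri and Stolman~\cite{KSS21}, we cut
along level sets of truncated random walk distributions. Most of these
distributions are concentrated on few vertices, because separators exist. The
distributions of adjacent vertices are close on average, by a known entropy
argument (see~\cite{BDKY15}). Given these two facts, pairwise independent
thresholds produce all the cuts at once.

\begin{proof}
Discard the loops and set $q:=30d$. Give every vertex $v$ a list of three
neighbours: the other ends of its edges, padded with copies of $v$. Consider the
random walk that stays put with probability $1/2$ and otherwise moves to a
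uniformly chosen entry of this list. Its transition matrix is symmetric. Write
$\Pi_T$ for the $T$-th power of this matrix, and put
\[
\delta_T(u,v):=\sum_c|\Pi_T(u,c)-\Pi_T(v,c)|.
\]
Sums over $c$ range over the vertices of $H$, and sums over $uv$ over its edges.

\medskip\noindent(Smoothness) We show that for some $T<q^5$,
\begin{equation}\label{eq:smooth}
\sum_{uv}\delta_T(u,v)\le 6N/q^2.
\end{equation}
Let $h(x):=-x\ln x$ and $\Phi_T:=\sum_{v,c}h(\Pi_T(v,c))$. Then
$0\le\Phi_T\le N\ln N$. From $h''(x)=-1/x$ we get, for $x,y\ge0$ and with
$0/0:=0$,
\[
h\Big(\frac{x+y}2\Big)\ge\frac{h(x)+h(y)}2+\frac{(x-y)^2}{8(x+y)}.
\]
The entry $\Pi_{T+1}(v,c)$ is the average of $(\Pi_T(v,c)+\Pi_T(u,c))/2$ over
the three neighbours $u$ of~$v$. Applying concavity and the displayed
inequality, and summing over $v$ and $c$, we get
\[
\Phi_{T+1}-\Phi_T
\ \ge\ \frac1{12}\sum_{uv}\sum_c
 \frac{(\Pi_T(u,c)-\Pi_T(v,c))^2}{\Pi_T(u,c)+\Pi_T(v,c)}
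\ \ge\ \frac1{24}\sum_{uv}\delta_T(u,v)^2.
\]
The last step is the Cauchy--Schwarz inequality, as the denominators sum to two.
Since $\ln N\le q$, some $T<q^5$ has $\sum_{uv}\delta_T(u,v)^2\le24N/q^4$. There
are at most $3N/2$ edges, so Cauchy--Schwarz gives~\eqref{eq:smooth}. Fix such a
$T$.

\medskip\noindent(Concentration) By Theorem~\ref{thm:lt} and the degree bound,
there is a set $Y_0$ of at most $N/q^6$ edges such that the components of
$H-Y_0$ have at most $r:=c_0q^{12}$ vertices. Here $c_0$ is an absolute integer
constant. The uniform distribution is stationary. So a walk of $T$ steps from a
uniformly random vertex uses an edge of $Y_0$ with probability at most
$T|Y_0|/(3N)\le1/q$.

Call $v$ \emph{good} if the distribution $\Pi_T(v,\cdot)$ gives weight at least
$1/2$ to some set of at most $r$ vertices. By Markov's inequality, all but at
most $2N/q$ vertices are good.

\medskip\noindent(Rounding) Let $p$ be a prime with $qN\le p\le2qN$, and let
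\[
y(v,c):=qp\cdot\max\Big\{0,\ \Pi_T(v,c)-\frac1{4r}\Big\}.
\]
Using Theorem~\ref{thm:walks} with error $1/(2qp)$, we compute integers
$w(v,c)\ge0$ with
\[
y(v,c)-2\le w(v,c)\le y(v,c).
\]
Identify the vertices with $1,\ldots,N$. For $\xi,\zeta\in\{0,\ldots,p-1\}$ set
\[
\theta_c:=(\xi c+\zeta)\bmod p,\qquad S_c:=\{v\mid\theta_c<w(v,c)\}.
\]
The columns of $\Pi_T$ sum to one, so $|S_c|\le4r$. Let $Y$ consist of the edges
that have exactly one end in some $S_c$, and the edges with an end outside
$\bigcup_cS_c$. Every component of $H-Y$ is a single vertex or is contained in
some $S_c$. So it has at most $4r=O(d^{12})$ vertices, whatever $T,\xi,\zeta$
are.

Now choose $\xi,\zeta$ uniformly at random. The $\theta_c$ are uniform and
pairwise independent. An edge $uv$ has exactly one end in $S_c$ with probability
at most
\[
|w(u,c)-w(v,c)|/p\ \le\ q\,|\Pi_T(u,c)-\Pi_T(v,c)|+2/p.
\]
By~\eqref{eq:smooth}, the expected number of edges of the first kind is at most
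$6N/q+3N^2/p\le9N/q$.

Let $v$ be good. If $w(v,c)\ge p$ for some $c$, then $v\in S_c$ always.
Otherwise the number of sets $S_c$ that contain $v$ has expectation
\[
\sum_cw(v,c)/p\ \ge\ q\Big(\frac12-\frac r{4r}\Big)-\frac{2N}p\ \ge\ \frac q5.
\]
Its variance is at most its expectation. By Chebyshev's inequality, $v$ lies in
no $S_c$ with probability at most $5/q$. So the expected number of edges of the
second kind is at most $3(2N/q+5N/q)$. Altogether, the expectation of $|Y|$ is
at most $30N/q=N/d$.

The algorithm tries all $T<q^5$ and all $\xi,\zeta$, and outputs the first $Y$
with $|Y|\le N/d$. It does not need to know $Y_0$. Apart from the calls to
Theorem~\ref{thm:walks}, it stores a constant number of integers of length
$O(\log(Nd))$.
\end{proof}

\section{A self-reduction for planar reachability}

In this section we prove Theorem~\ref{thm:self}. We work with the question
whether a given edge $e$ is cyclic, since by~\eqref{eq:dual} this question can
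be passed to the dual.

One round of the self-reduction shrinks $Z_0$ without enlarging the other three
root sets. We cover the digraph by an out-forest with about as many trees as the
frame has elements. Then we select a small fraction of the trees, in such a way
that they separate the digraph into pieces with small frames. The subroutine
finds, piece by piece, the vertices reachable from the selected trees or from
$e$. All other vertices are deleted, and so the unselected roots are no longer
needed.

\subsection{Forests}

In an acyclic digraph one gets an out-forest by choosing an incoming edge at
every vertex that has one~\cite{SBV10}. In general this choice creates cycles.
We bound their number by emptying them.

\begin{lem}\label{lem:forest}
Given a plane digraph $G$, a frame $Z$ of size $k$ and an edge $e$, one can
compute in logarithmic space
\begin{itemize}
\item[--] a connected subgraph $H$ containing $e$, such that $e$ is cyclic in
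$H$ if and only if it is cyclic in~$G$;
\item[--] a frame $Z'$ of $H$ with $|Z'_i|\le|Z_i|$ for all $i$;
\item[--] a spanning out-forest of $H$ with at most $k+1$ trees.
\end{itemize}
\end{lem}

\begin{proof}
Choose an incoming edge at every vertex that is neither a source nor the head
of~$e$. The cycles formed by chosen edges are pairwise disjoint, and none of
them uses $e$. Each bounds an open disc that does not meet $e$. Two such discs
are nested or have disjoint closures. Let $H$ result from deleting all vertices
and edges inside these discs. It contains $e$ and the boundary cycles of the
maximal discs.

Define $\pi:V(G)\to V(H)$ as follows. It fixes the vertices of $H$, and it maps
all vertices inside a maximal disc to one vertex on the boundary of that disc.
If $(u,v)$ is a deleted edge, then $\pi(u)$ and $\pi(v)$ lie on a common cycle
of $H$. So $\pi(u)$ reaches $\pi(v)$ in $H$ for every edge $(u,v)$ of $G$.

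It follows that $H$ is connected and that reachability between its vertices is
the same as in~$G$. It also follows that $Z'_0:=\pi(Z_0)$ and $Z'_2:=\pi(Z_2)$
are root sets of $H$ and $H^\rev$. Let $Z'_1,Z'_3$ be the projections of
$Z_1,Z_3$ to $H$.

The chosen edge of a vertex of $H$ is not deleted. Indeed, either the vertex
lies outside all the closed discs, or it lies on a boundary cycle together with
its chosen edge. Each remaining cycle of chosen edges bounds its own face of $H$
without switches. By Lemma~\ref{lem:index}, there are at most $|Z'_1|+|Z'_3|$
such cycles. Removing one edge from each of them turns the chosen edges into a
spanning out-forest of $H$. It has at most $|Z_0|+1+|Z'_1|+|Z'_3|\le k+1$ roots.

The cycles are found by following chosen edges backwards. A face lies in the
disc of a cycle $C$ if and only if it is not connected to $\lf(e)$ in $G^*$
after removing the duals of the edges of $C$. So everything is computable in
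logarithmic space.
\end{proof}

\subsection{Pieces}

\begin{lem}\label{lem:pieces}
Let an input of length $n$ consist of a plane digraph $G$, a number $k\le n$, a
frame $Z$ of size at most $k$, and a spanning out-forest $F$ with at most $k+1$
trees. Given also an integer $d\ge\log k$, one can compute in space
$\tO(\log(nd))$
\begin{itemize}
\item[--] at most $k/d$ trees of $F$, called \emph{selected};
\item[--] a list of connected subgraphs of $G$, called \emph{pieces}, each with
a frame of size $O(d^{12})$.
\end{itemize}
They have the following property. If a path of $G$ has at least one edge, and no
vertex of it except possibly the first is in a selected tree, then the path lies
in a piece.
\end{lem}

\begin{proof}
Add auxiliary edges inside the faces of $G$, fanning out from one corner of each
face, so that all faces have length at most three. Call the resulting plane
graph $M$, and its faces \emph{cells}. For each $i$ and each $z\in Z_i$, put a
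\emph{mark} on one cell: a cell incident with $z$ if $z$ is a vertex, and a cell
inside $z$ if $z$ is a face. A cell receives at most eight marks.

Let $D$ be the undirected graph on the cells formed by the duals of the edges of
$M$ outside $F$. We identify edges of $D$ with the corresponding edges of $M$.
The graph $D$ is planar and has maximum degree at most three. The forest $F$
extends to an undirected spanning tree of $M$ by at most $k$ edges, and the
edges outside a spanning tree form a spanning tree of the dual. So $D$ is
connected, and it has at most $k$ edges more than a tree.

\medskip\noindent(Dividing the cells) Take a spanning tree of $D$. Call a cell a
\emph{terminal} if it is marked or is an end of an edge of $D$ outside this
tree. There are at most $3k$ terminals. Take the least subtree containing them,
and add the edges outside the tree. Then suppress the nonterminal cells of
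degree two.

The result is a planar graph $H$ with at most $6k$ vertices and maximum degree
at most three. Its edges stand for internally disjoint paths of $D$. The rest of
$D$ consists of trees, each attached at a single cell.

Apply Proposition~\ref{prop:divide} to $H$ with $12d$ in place of $d$. For each
edge it returns, pick one edge on the corresponding path of $D$. This gives a
set $Y$ of at most $k/(2d)$ edges. We select those trees of $F$ that contain an
end, in $M$, of an edge of $Y$. There are at most $k/d$ of them.

For a component $K$ of $D-Y$, let $G_K$ be the subgraph of $G$ formed by the
edges of $G$ that have a cell of $K$ on at least one side. The pieces are the
components of the digraphs $G_K$.

Fix $K$. Let $Y_K$ be the set of edges of $Y$ with a side in $K$, and let
$b:=|Y_K|$. The vertices of $H$ that lie in $K$ belong to one component of the
divided graph, so there are $O(d^{12})$ of them. Every marked cell of $K$ is one
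of these vertices. Every edge of $Y_K$ comes from an edge of $H$ incident with
one of them. Hence
\begin{equation}\label{eq:few}
K\text{ carries }O(d^{12})\text{ marks, and }b=O(d^{12}).
\end{equation}

\medskip\noindent(The border of $K$) A vertex is \emph{inner} if all its
incident cells are in $K$. It is a \emph{border vertex} if some but not all of
them are. A \emph{border edge} is an edge of $M$ with exactly one side in $K$.
A border edge outside $F$ belongs to $Y_K$. Let $F_K$ be the out-forest formed
by the border edges in $F$.

Going around a border vertex, we pass a positive even number of half-edges of
border edges. This has two consequences:
\begin{itemize}
\item[(i)] every border vertex is an end of an edge of $Y_K$ or lies in $F_K$;
\item[(ii)] every vertex of degree one in $F_K$ is an end of an edge of $Y_K$.
\end{itemize}
Each tree of $F_K$ has at least two vertices of degree one. By (ii), $F_K$ has
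at most $b$ trees, and each lies in a selected tree. By (i), every border vertex
lies in a selected tree.

So a vertex outside the selected trees is inner for some component of $D-Y$. Two
adjacent such vertices share a cell, and thus are inner for the same component.
All edges of $G$ at an inner vertex of $K$ belong to $G_K$. This proves the
claimed property of paths.

\medskip\noindent(Frames of the pieces) Let $X$ consist of the ends of the edges
of $Y_K$ and the roots of $F_K$. Then $|X|\le3b$. A vertex of $F_K$ is reachable
in $F_K$ from a root. It also reaches a sink of $F_K$, which has degree one and
so is in $X$ by (ii). Since $F_K\subseteq G_K$, it follows from (i) that every
border vertex of $G_K$ is reachable from $X$, and reaches $X$, within $G_K$.

Let $C$ be a component of $G_K$. For $i\in\{0,2\}$ put
\[
Z_i^C:=V(C)\cap\big(X\cup\{z\in Z_i\mid\text{the mark of $z$ is in }K\}\big).
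\]
Given a vertex $v$ of $C$, take a path in $G$ from $Z_0$ to $v$ and follow it
backwards. As long as the current vertex is inner, the next edge belongs to $C$.
So within $C$ we arrive at a border vertex, or at an inner vertex in $Z_0$,
whose mark is in $K$. Hence $Z_0^C$ is a root set of $C$. Symmetrically, $Z_2^C$
is a root set of $C^\rev$.

Let $Z_1^C,Z_3^C$ be the projections of $Z_1,Z_3$ to $C$. By
Lemma~\ref{lem:frames}, $Z^C$ is a frame of $C$. It remains to bound the
projections. Since $D$ is connected, $D-K$ has at most $b$ components. An edge
between two cells outside $K$ does not belong to $C$. So each component of $D-K$
lies in a single face of $C$. Therefore the faces in $Z_1\cup Z_3$ whose marks
are outside $K$ have at most $b$ images.

In total, $|Z^C|$ exceeds the number of marks in $K$ by at most
$2|X|+2b\le8b$. By~\eqref{eq:few}, $|Z^C|=O(d^{12})$.

Besides one application of Proposition~\ref{prop:divide}, the construction uses
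a fixed number of logarithmic space steps.
\end{proof}

We can now carry out one round.

\begin{prop}[Pruning]\label{prop:prune}
Let $(G,Z,e)$ be a plane digraph with a frame of size $k$ and an edge, of total
length $n$, and let $d\ge\log k$ be an integer. One can compute a connected
subgraph $G'$ containing $e$ and a frame $Z'$ of $G'$ such that $e$ is cyclic in
$G'$ if and only if it is cyclic in $G$, and
\[
|Z'_0|\le k/d+2,\qquad|Z'_i|\le|Z_i|\quad\text{for }i=1,2,3.
\]
The computation calls a subroutine for \fstcon{} on instances of length
$n^{O(1)}$ and parameter $O(d^{12})$. If each call needs space at most $\sigma$,
then it runs in space $O(\sigma)+\tO(\log(nd))$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:forest} we may assume that the frame has size at most $k$ and
that $G$ comes with a spanning out-forest with at most $k+1$ trees. Apply
Lemma~\ref{lem:pieces}.

Let $R$ consist of the ends of $e$ and the roots of the selected trees. Let $W$
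consist of the ends of $e$ and all vertices of the selected trees. The same set
$U$ of vertices is reachable from $R$ and from $W$. A shortest path from $W$ to
a vertex meets $W$ only in its first vertex. So $v\in U$ if and only if $v\in W$
or some $w\in W$ reaches $v$ inside a piece. We decide this by trying all pieces
and all $w$, with one call to the subroutine at a time.

Let $G'$ be the component of the induced subgraph $G[U]$ that contains $e$.
Every edge of $G$ whose tail is in $G'$ belongs to $G'$. Hence every cycle
through $e$ lies in $G'$, and $Z'_2:=Z_2\cap V(G')$ is a root set of
$(G')^\rev$. By the definition of $U$, the set $Z'_0:=R\cap V(G')$ is a root set
of $G'$. For $Z'_1$ and $Z'_3$ we take the projections of $Z_1$ and $Z_3$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:self}}

We may assume that $n$ exceeds any fixed constant. Apply Theorem~\ref{thm:adr}
and add an edge $e_0$ from $t$ to $s$. The result is planar, and $e_0$ is cyclic
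if and only if the given instance is positive. Let $G_0$ be a planar embedding
of the component of $e_0$, and let $Z^0$ be its trivial frame.

We define a chain of triples $(G_j,Z^j,e_j)$. To get the next triple, apply
Proposition~\ref{prop:prune} to $(G_j,Z^j,e_j)$, obtaining $G'$ and $Z'$, and
pass to the dual:
\[
(G_{j+1},Z^{j+1},e_{j+1}):=\big((G')^*,\ (Z'_1,Z'_2,Z'_3,Z'_0),\ e_j^*\big).
\]
By Lemma~\ref{lem:frames}, $Z^{j+1}$ is a frame of $G_{j+1}$. The number of
edges never increases, so all triples have length $n^{O(1)}$, with an exponent
independent of $j$. As $d\ge\log^2n$ and $n$ is large, the proposition is always
applicable, and $d\ge64$. By~\eqref{eq:dual}, $e_{j+1}$ is cyclic if and only if
$e_j$ is not.

Suppose the four sets of $Z^j$ have size at most $m$ each, where $m\ge4$. The
next round replaces the first of them by a set of size at most
\[
4m/d+2\ \le\ \max\{4,\,8m/d\}\ \le\ \max\{4,\,m/\sqrt d\}\ \le\ m,
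\]
and moves this set to the last position. The other sets do not grow. So after
four rounds each of the four sets has size at most $\max\{4,m/\sqrt d\}$.

It follows that $|Z^J|\le16$ for a number $J=O(\log n/\log d)$ that is a
multiple of four and is easily computed from $n$ and $d$. One more call to the
subroutine tells us whether the head of $e_J$ reaches its tail, that is, whether
$e_J$ is cyclic. Since $J$ is even, this is the answer to the given instance.

As in~\eqref{eq:cem}, no member of the chain is stored. By
Section~\ref{sec:space} and Proposition~\ref{prop:prune}, the total space is
$O\big(J\cdot(\sigma+\tO(\log n))\big)$.\qed

\section{A deterministic reachability algorithm}

\subsection{Proof of Theorem~\ref{thm:main}}

The kernel of an instance with parameter $O(d^{12})$ has $O(d^{48})$ vertices
and edges. After renumbering its vertices, it has length at most $d^c$ for all
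$d\ge2$, where $c$ is a fixed positive integer. Let $\ell_0$ be a sufficiently
large constant.

\begin{center}
\fbox{\begin{minipage}{13.5cm}
Algorithm $\mathbb A$\\
\textit{input:} an instance of \pstcon{} of length $n$\\
\textit{output:} whether $t$ is reachable from $s$
\begin{enumerate}
\item Set $\ell:=\lceil\log n\rceil$. If $\ell\le\ell_0$, answer by exhaustive
search.
\item Set
$\tau:=\big\lfloor\ell\big/\big(c\cdot2^{\lceil\sqrt{\log\ell}\,\rceil}\big)\big\rfloor$
and $d:=2^\tau$.
\item Run the algorithm of Theorem~\ref{thm:self} with this $d$. Answer each
call to the subroutine by running $\mathbb A$ on the kernel given by
Theorem~\ref{thm:kernel}.
\end{enumerate}
\end{minipage}}
\end{center}

Write $\lambda:=\log\ell$. For $\ell>\ell_0$ we have $\log^2n\le d\le n$ and
\begin{equation}\label{eq:tau}
c\tau\le\ell\cdot2^{-\sqrt\lambda},\qquad
\ell/\tau\le4c\cdot2^{\sqrt\lambda}.
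\end{equation}
The recursive calls have inputs of length at most $2^{c\tau}$, and
$c\tau<\ell$. So $\mathbb A$ terminates, and it is correct by
Theorems~\ref{thm:kernel} and~\ref{thm:self}.

Let $S(\ell)$ be the maximal space used by $\mathbb A$ on inputs of length at
most $2^\ell$. The bits of a kernel are recomputed on demand, so a call to the
subroutine needs space $O(\ell+S(c\tau))$. By Theorem~\ref{thm:self}, there is a
constant $C$ such that on an input with $\lceil\log n\rceil=\ell>\ell_0$ the
algorithm uses space at most
\begin{equation}\label{eq:rec}
C\cdot\frac\ell\tau\cdot\ell\lambda^C\ +\ C\cdot\frac\ell\tau\cdot S(c\tau).
\end{equation}

Choose $\gamma\ge2$ with $2^{\gamma/2}\ge2Cc$. We show by induction on $\ell$
that
\[
S(\ell)\le\Gamma\cdot\ell\cdot2^{\gamma\sqrt{\log\ell}}
\]
for a sufficiently large constant $\Gamma$. This is clear for $\ell\le\ell_0$.
The right-hand side increases with~$\ell$, so for larger $\ell$ it suffices to
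bound~\eqref{eq:rec}.

By~\eqref{eq:tau}, the first term of~\eqref{eq:rec} is at most
$4Cc\,\ell\,\lambda^C2^{\sqrt\lambda}$. Since $\gamma\ge2$ and
$\lambda^C=O(2^{\sqrt\lambda})$, this is at most
$\frac12\Gamma\ell\,2^{\gamma\sqrt\lambda}$ if $\Gamma$ is large enough. For the
second term, \eqref{eq:tau} gives
\[
\sqrt{\log(c\tau)}\ \le\ \sqrt{\lambda-\sqrt\lambda}\ \le\ \sqrt\lambda-\tfrac12.
\]
By the induction hypothesis, the second term is therefore at most
\[
C\cdot\frac\ell\tau\cdot\Gamma c\tau\cdot2^{\gamma\sqrt\lambda-\gamma/2}
\ \le\ \tfrac12\Gamma\ell\,2^{\gamma\sqrt\lambda}.
\]
Adding the two bounds completes the induction and the proof.\qed

\subsection{Corollaries}

Replacing $n$ by $n^{O(1)}$ changes only the constants in the bound of
Theorem~\ref{thm:main}. So the bound holds for every problem that reduces to
\pstcon{} in logarithmic space. This proves Corollary~\ref{cor:nl}, and it also
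gives the following.

\begin{cor}
The following problems are decidable in space
$\log n\cdot2^{O(\sqrt{\log\log n})}$.
\begin{enumerate}
\item Reachability in digraphs given with an embedding in a fixed surface.
\item Reachability in digraphs without a $K_{3,3}$ minor, and in digraphs
without a $K_5$ minor.
\item Whether two given sequences of points with integer coordinates have
discrete Fr\'echet distance at most a given rational number $\delta$.
\end{enumerate}
\end{cor}

\begin{proof}
The problems in (1) and (2) reduce to \pstcon{} in logarithmic space,
by~\cite{KV10} and~\cite{TW09} respectively.

For (3), let the sequences be $x_1,\ldots,x_l$ and $y_1,\ldots,y_m$. Take as
vertices the pairs $(i,j)$ with $\|x_i-y_j\|\le\delta$. Draw an edge from
$(i,j)$ to each of $(i+1,j)$, $(i,j+1)$ and $(i+1,j+1)$ that is a vertex. This
digraph is planar and computable in logarithmic space. By definition, the
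distance is at most $\delta$ if and only if $(1,1)$ and $(l,m)$ are vertices and
the former reaches the latter.
\end{proof}

For (3) this improves the bound $O(\log^2n)$ recorded in~\cite{CDK26}.

\section{Summary and future directions}

We have shown that directed planar reachability is decidable in space
$\log^{1+o(1)}n$ (Theorem~\ref{thm:main}). Parameterized by the size of a frame,
the problem has a planar kernel of polynomial size that is computable in
logarithmic space (Theorem~\ref{thm:kernel}). Any frame can be shrunk to
constant size in $O(\log n/\log d)$ rounds that solve only instances with
parameter polynomial in $d$ (Theorem~\ref{thm:self}).

We have not shown that the problem is in L, and our analysis does not give
polynomial running time. The factor $2^{O(\sqrt{\log\log n})}$ arises because
each level of the recursion~\eqref{eq:rec} loses a constant factor. It would
remain even if Proposition~\ref{prop:divide} held with logarithmic space. Can it
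be reduced to a polynomial in $\log\log n$?

The proof of Proposition~\ref{prop:divide} uses planarity only through the
existence of separators. The kernel and the chain, however, both depend on
duality. We do not know whether space $o(\log^2n)$ suffices for reachability in
every class of digraphs that excludes a fixed minor, or for computing distances
in planar digraphs.

\end{document}
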